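\documentclass[oneside,11pt]{amsart}
\usepackage[a4paper,width=170mm,top=27mm,bottom=27mm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\pt}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\numberwithin{equation}{section}

\begin{document}
\title[Periodic NLS with random data of positive regularity]{Almost sure local well-posedness for the non-algebraic NLS on $\T^d$ at every positive regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Schr\"odinger equation on $\T^d$ with nonlinearity $\pm|u|^au$ and Gaussian data of Sobolev regularity just below $s$. Luo recently proved almost sure local well-posedness when the scaling index satisfies $0<s_{\mathrm c}<1+a$ and $s$ is slightly smaller than $s_{\mathrm c}$. We prove it for every $s>0$, which is the whole range in which the data are functions. For $0<s<1$ we also remove all restrictions on $d$ and $a$, and we show that the solution is H\"older continuous in space. The proof uses Gaussian concentration, the translation invariance of the data, and a smoothing effect of the random high frequencies on the nonlinearity.
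\end{abstract}
\keywords{Nonlinear Schr\"odinger equation, random data, non-algebraic nonlinearity, concentration of measure}
\maketitle

\section{Introduction}
Let $d\ge1$ and $a>0$. This paper concerns the nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
(i\pt_t+\Delta)u=\lambda F(u),\qquad F(z)=|z|^az,\qquad\lambda=\pm1,
\end{equation}
on $\T^d=(\R/2\pi\Z)^d$, whose scaling index is $s_{\mathrm c}=\frac d2-\frac2a$. The initial value is
\begin{equation}\label{data}
\phi^\omega(x)=\sum_{n\in\Z^d}\langle n\rangle^{-d/2-s}g_n(\omega)e^{in\cdot x},
\end{equation}
with independent standard complex Gaussians $g_n$. Almost surely $\phi^\omega$ lies in $H^{s'}$ exactly when $s'<s$. For $s\le0$ it is not an integrable function, and $F(\phi^\omega)$ has no pointwise meaning. Our purpose is to solve \eqref{nls} for all positive $s$, however far below $s_{\mathrm c}$.

\subsection{Background and earlier results}
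The random data theory of the periodic NLS was started by Bourgain \cite{B94,B96} in his work on Gibbs measures. In \cite{B96} the solution is written as the random free wave plus a remainder that is smooth enough for deterministic methods. Burq and Tzvetkov \cite{BT} used such a decomposition for supercritical wave equations. Combined with a gauge transform, it gave solutions slightly below the scaling index for the quintic NLS on $\T^3$ (Nahmod and Staffilani \cite{NS}) and for the cubic NLS on $\T^d$, $d\ge3$ (Yue \cite{Yue}).

When $a$ is an even integer, much more is known. Deng, Nahmod and Yue \cite{DNY1,DNY2} introduced random averaging operators and random tensors, and in \cite{DNY2} they solved the Wick ordered equation for all $s>-1/a$. Their solution is an expansion in multilinear Gaussians, which requires $F$ to be a polynomial.

For other powers, Oh, Okamoto and Pocovnicu \cite{OOP} treated random data for the energy-critical equation on $\R^5$ and $\R^6$. On the torus, the deterministic critical theory is due to Lee \cite{Lee} for $d=3$, $a\ge2$, and to Kwak and Kwon \cite{KK} whenever $0<s_{\mathrm c}<1+a$.

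The work closest to ours is that of Luo \cite{Luo}. Under the condition $0<s_{\mathrm c}<1+a$, he refined the bilinear estimates of \cite{KK} and proved almost sure local well-posedness for
\[
s_{\mathrm c}-\delta_0<s<s_{\mathrm c},
\]
where $\delta_0>0$ is a small unspecified constant. After a gauge transform, his solution belongs to $e^{it\Delta}\phi^\omega+Y^{s_{\mathrm c}+\e_0}$, where $\e_0>0$ and $Y^s$ is the space of \cite{HTT}. We know of no other result for the data \eqref{data} below scaling with a non-algebraic power.

\subsection{Main result}
Put $I_T=[-T,T]$. Solutions are understood in the Duhamel sense. With Littlewood--Paley projections $P_N$, define
\[
p=\frac{a(d+2)}2,\qquad\|u\|_{\cB^\beta(I)}=\sup_NN^\beta\|P_Nu\|_{L^p(I\times\T^d)},\qquad\cB(I)=\bigcup_{\beta>0}\cB^\beta(I).
\]

\begin{theorem}\label{main}
Let $d\ge1$, $a>0$ and $s>0$. Assume at least one of the conditions
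\[
\mathrm{(A)}\quad s<1,\qquad\qquad\mathrm{(B)}\quad0<s_{\mathrm c}<1+a.
\]
Fix $0<s'<\min\{s,1+a\}$. There are $C,c,\gamma>0$ such that for every $0<T\le1$ there is an event $\Omega_T$ with
\[
\PP(\Omega_T^c)\le C\exp(-cT^{-\gamma})
\]
on which \eqref{nls} has a solution $u^\omega\in C(I_T;H^{s'})$ with $u^\omega(0)=\phi^\omega$. Moreover:
\begin{itemize}
\item[(i)] Under {\rm(A)}, $u^\omega\in C(I_T;C^{s'}(\T^d))$, and it is the only bounded solution.
\item[(ii)] Under {\rm(B)}, $u^\omega\in\cB(I_T)$, and it is the only solution in $C(I_T;L^2)\cap\cB(I_T)$.
\item[(iii)] For $\omega,\omega'\in\Omega_T$ one has $\|u^\omega-u^{\omega'}\|_{L_t^\infty L_x^2}\le C\|\phi^\omega-\phi^{\omega'}\|_{L^2}$.
\end{itemize}
\end{theorem}

Condition (B) is the hypothesis of \cite{Luo}, so the small constant $\delta_0$ is replaced by $s_{\mathrm c}$. For example, the energy-critical equation is covered for all $s>0$ in every dimension $d\ge3$. Condition (A) places no restriction on $d$ or $a$. It includes the case $s_{\mathrm c}\ge1+a$, which lies outside the deterministic theorem of \cite{KK}.

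By the Strichartz estimates, Luo's solution belongs to $\cB(I_T)$ once the gauge is undone. It therefore equals ours in his range of $s$, and (ii) gives its uniqueness in a larger class. For smaller $s$ we do not claim that the nonlinear part of the solution lies in $H^{s_{\mathrm c}}$. The case in which both $s\ge1$ and $s_{\mathrm c}\ge1+a$ is left open. For even $a$, existence is not new, in view of \cite{DNY2}.

\subsection{Ideas of the proof}\mbox{}

\smallskip\noindent\emph{(i) Concentration and translations.}
As long as solutions are bounded, the flow is Lipschitz in $L^2$. By Bernstein's inequality, $P_Nu(t,x)$ is then a Lipschitz function of $(g_n)_{|n|>M}$ with constant $(N/M)^{d/2}M^{-s}$. If $M$ is slightly smaller than $N$, it stays within about $N^{-s}$ of its average over these variables. By translation invariance, translating this average in $x$ has the same effect as translating only the modes $|n|\le M$ of the data. For smooth $F$ the average of $u$ therefore varies at the length scale $1/M$, and $P_N$ almost annihilates it.

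\smallskip\noindent\emph{(ii) A compact family of data.}
A true conditional expectation would involve exceptional data, for which we have no bounds. We average instead over a compact family of resampled data. The family is small enough that concentration holds for all its members at once. This permits an ordinary continuity argument in time.

\smallskip\noindent\emph{(iii) Smoothing of the nonlinearity.}
For $s<1$ the high modes move $u(t,x)$ by about $M^{-s}$, which is also the variation of the low modes over a distance $1/M$. Averaging should thus smooth $F$ at the scale needed in (i). We prove this by comparing a bounded number of regularizations of the equation. At each step, the rapidly oscillating terms are removed by non-stationary phase and the others are expanded around the next regularization.

\smallskip\noindent\emph{(iv) The case $s\ge1$.}
Here the non-smooth part of $F(u)$ has size about $N^{-1-a}$ at frequency $N$. Under (B), Strichartz estimates suffice to control it.

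\smallskip
Section \ref{s2} contains the notation and the auxiliary tools. Section \ref{s3} introduces the resampled data. Section \ref{s4} proves the nonlinear estimates for $s<1$. Section \ref{s5} proves Theorem \ref{main}.

\section{Notation and auxiliary tools}\label{s2}
\subsection{Basic notation}
The letters $K,M,N,\Lambda$ denote dyadic integers, and $\delta,\e$ denote powers of two that are at most $2$. The \emph{shell} $K$ is $\{K/2<|n|_\infty\le K\}$, with the origin added when $K=1$. The multiplier $P_{\le K}$ has symbol $m(n/K)$, where $0\le m\le1$ is smooth, even, equal to $1$ on $[-1,1]^d$ and supported in $[-2,2]^d$. We set $P_K=P_{\le K}-P_{\le K/2}$ and $P_1=P_{\le1}$.

We identify $\C$ with $\R^2$. Derivatives $D^j$, scalar products $\xi\cdot z$ and linearity are understood over $\R$. Since $\overline{\phi^\omega}$ has the law of $\phi^\omega$, it is enough to consider positive times. We write $I=[0,t_0]\subset[0,T]$, and $\|\cdot\|_\infty$ is the supremum norm on $I\times\T^d$. We may assume that $T$ is small, by enlarging the constant $C$ of Theorem \ref{main}.

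\subsection{Constants and their order of choice}
Until the end of Section \ref{s51} we assume $0<s<1$. Put
\[
\alpha=\tfrac12\min\{a,1\},\qquad\beta=\frac{s\alpha^2}{4(d+2)},\qquad C_0=\Big\lceil\frac{6(d+2)}{s\alpha}\Big\rceil.
\]
Next choose $\eta>0$ small in terms of $d,a,s,s'$, and put
\[
\nu=\eta^4,\qquad\sigma=s-\nu>\max\{s',s/2\},\qquad n_K=\lceil K^{\nu^2}\rceil.
\]
Finally choose $T$ small, and put
\[
N_0=T^{-1/(2d+4)},\qquad\kappa=N_0^{-\nu^2/(1+a)},\qquad\mu=\lambda\kappa^{-a}.
\]
If $u$ solves \eqref{nls}, then $\kappa u$ solves it with $\mu$ in place of $\lambda$. We have $\kappa^{-1},|\mu|\le N_0^{\nu^2}$ and $|\mu|T\le T^{1/2}$.

The constant in an exponent $O(\cdot)$ depends only on $d,a,s$. Other constants may also depend on $\eta$, on orders of differentiation and on numbers of points, but never on $T$ or on dyadic parameters. A quantity depending on $N\ge N_0$ is \emph{negligible} if, for every $D$, it is at most $N^{-D}$ once $T$ is small in terms of $D$. In the end only one value of $D$ is used. Constants and powers of $\log N$ are absorbed by $N^{\nu^2}$.

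\subsection{The regularized equation}
Let $\widetilde F$ be the product of $F$ with a smooth compactly supported function equal to $1$ on $\{|z|\le C_*\}$. The constant $C_*=C_*(d,a,s)$ is specified in Section \ref{s32}. Take a Littlewood--Paley decomposition $\widetilde F=\sum_{\delta\le1}F_\delta$ on $\R^2$, with $\widehat{F_\delta}$ supported in $|\xi|\le2/\delta$, and also in $|\xi|\ge1/(2\delta)$ if $\delta<1$. The Fourier transform of $\widetilde F$ is a symbol of order $-3-a$. Hence
\[
|D^jF_\delta(z)|\les\delta^{1+\alpha-j}\langle z/\delta\rangle^{-2},\qquad j\ge0.
\]
For a sequence $\mathbf c=(c_\delta)$ in $[0,1]$ let $G_\delta=\sum_{\delta\le\delta'\le1}c_{\delta'}F_{\delta'}$, so that $G_2=0$. Uniformly in $\mathbf c$,
\begin{equation}\label{Gb}
\|G_\delta\|_{C^{1,\alpha}}\les1,\qquad|D^2G_\delta(z)|\les(\delta+|z|)^{\alpha-1},\qquad|D^jG_\delta|\les\delta^{1-j}\quad(j\ge1).
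\end{equation}
Given $\Lambda$ and an initial value with spectrum in $|n|_\infty\le\Lambda$, let $u_\delta$ solve
\begin{equation}\label{reg}
(i\pt_t+\Delta)u_\delta=\mu P_{\le\Lambda}G_\delta(u_\delta),\qquad\text{and put}\quad w_\delta=u_\delta-u_{2\delta}.
\end{equation}
This is a smooth, globally Lipschitz ODE, and $u_2$ is the free solution. With $V_\delta=DG_\delta(u_\delta)$, we write the solution of
\[
(i\pt_t+\Delta)v=\mu P_{\le\Lambda}(V_\delta v+f),\qquad v(0)=k,
\]
as $v=S_\delta k+\cK_\delta f$. By Gronwall's inequality, $S_\delta:L^2\to L^\infty_tL^2_x$ and $\cK_\delta:L^\infty_tL^2_x\to L^\infty_tL^2_x$ are uniformly bounded.

\begin{lemma}\label{L2}
Let primes refer to a second initial value. Then
\begin{equation}\label{basic}
\|w_\delta\|_{L^\infty_tL^2_x}\les T^{1/2}\delta^{1+\alpha},\qquad\|u_\delta-u'_\delta\|_{L^\infty_tL^2_x}\les\|u_\delta(0)-u_\delta'(0)\|_{L^2}.
\end{equation}
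If $\|w_\delta\|_\infty\les\delta$, then for $t\in I$,
\begin{equation}\label{four}
\|(w_\delta-w'_\delta)(t)\|_{L^2}\les|\mu|\delta\int_0^t\big\|(\delta+|u_\delta|)^{\alpha-1}(u_{2\delta}-u'_{2\delta})\big\|_{L^2}\,dt'.
\end{equation}
\end{lemma}
\begin{proof}
Gronwall's inequality gives \eqref{basic}. At a fixed point $(t,x)$ let $H(z)=G_\delta(z+w_\delta)-G_{2\delta}(z)$. Then $|DH(z)|\les\delta(\delta+|z|)^{\alpha-1}$. The nonlinear term in the equation for $w_\delta-w_\delta'$ is
\[
H(u_{2\delta})-H(u'_{2\delta})+G_\delta(u'_{2\delta}+w_\delta)-G_\delta(u'_{2\delta}+w'_\delta).
\]
The second difference is $O(|w_\delta-w_\delta'|)$. For the first, use $\delta+|u_{2\delta}|\sim\delta+|u_\delta|$ and the inequality $\int_0^1(\delta+|z+\tau z'|)^{\alpha-1}d\tau\les(\delta+|z|)^{\alpha-1}$, which holds since $\alpha>0$. Gronwall's inequality gives \eqref{four}.
\end{proof}

\subsection{Test functionals}
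Equip $I\times\T^d$ with the distance $|t-t'|^{1/2}+|x-x'|$. A \emph{test functional} is a map
\[
\ell(f)=\sum_{j=1}^J\xi_j\cdot f(y_j),\qquad\xi_j\in\C,\quad y_j\in I\times\T^d.
\]
Let $\|\ell\|_K$ be the supremum of $\ell(f)$ over functions on $\{y_1,\dots,y_J\}$ with $|f|\le1$ and Lipschitz constant at most $K$. It increases with $K$ and is at most $\sum|\xi_j|$. If $f$ has spatial spectrum in $|n|_\infty\le2K$, Bernstein's inequality gives
\begin{equation}\label{pair}
|\ell(f)|\les\|\ell\|_K\big(\|f\|_\infty+K^{-2}\|(i\pt_t+\Delta)f\|_\infty\big).
\end{equation}
The next lemma is a converse for free waves. It is a form of local nondeterminism, a notion due to Berman \cite{Berman}.

\begin{lemma}\label{lnd}
Let $T$ be small in terms of $J$. Suppose that $\|\ell\|_K\le(K/K_0)^s\|\ell\|_{K_0}$ for all $K\ge K_0$. Then there are $K$ with $K_0\le K\les_JK_0$ and a function $k$ with spectrum in the shell $K$ such that
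\[
\|k\|_{L^2}\le K^{-d/2},\qquad\ell(e^{it\Delta}k)\gtrsim_J\|\ell\|_{K_0}.
\]
\end{lemma}
\begin{proof}
Normalize $\|\ell\|_{K_0}=1$. Take dyadic constants $1\ll B_0\ll B_1\ll\dots\ll B_{J^2}$. For some $r<J^2$, no distance between the points lies in $((K_0B_{r+1})^{-1},(K_0B_r)^{-1}]$. The points then form clusters of diameter at most $(K_0B_{r+1})^{-1}$, separated by more than $(K_0B_r)^{-1}$. Choose a point $y_C$ in each cluster $C$, let $\xi_C$ be the sum of its weights, and put $\ell_0(f)=\sum_C\xi_C\cdot f(y_C)$.

Set $K=K_0B_0B_r$. If $f$ is $K$-Lipschitz, the function equal to $f-f(y_C)$ on each $C$ is $K$-Lipschitz and bounded by $K/(K_0B_{r+1})$. Therefore
\begin{equation}\label{clus}
|(\ell-\ell_0)(f)|\le\frac K{K_0B_{r+1}}\|\ell\|_{K_0B_{r+1}}\le B_0B_rB_{r+1}^{s-1}\le B_0^{-1},
\end{equation}
where we used $s<1$. Applying this to an extremizer for $\|\ell\|_{K_0}$, we see that the largest weight satisfies $|\xi_C|\ge1/(2J)$.

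Let $f_0(t,x)$ be the mean of $e^{i(n\cdot x-|n|^2t)}$ over $n\in(K/2,K]^d\cap\Z^d$. It is a product of one-dimensional sums. Van der Corput's estimate \cite[Theorem 2.2]{GK} bounds such a sum by $C(K|t|^{1/2}+|t|^{-1/2})$. Together with summation by parts, this gives
\[
|f_0(t,x)|\les\min\Big\{|t|^{1/2}+(K^2|t|)^{-1/2},\ \frac{1+K^2|t|}{K|x|}\Big\}.
\]
Distinguishing whether $K^2|t|\ge B_0^{1/2}$, we get $|f_0(y_{C'}-y_C)|\les T^{1/2}+B_0^{-1/4}$ for $C'\ne C$. We may thus assume that these values are at most $1/(2J)$. For $f=f_0(\cdot-y_C)\xi_C/|\xi_C|$ it follows that $\ell_0(f)\ge1/(4J)$. Since $f$ is $O(K)$-Lipschitz, \eqref{clus} gives $\ell(f)\ge1/(8J)$. Finally, $f$ is a free wave of $L^2$ norm $O(K^{-d/2})$.
\end{proof}

\subsection{A probabilistic tool}
We use concentration in place of chaos expansions. This is similar in spirit to the spectral gap method for parabolic equations \cite{LOTT,CM}.

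\begin{lemma}\label{conc}
Let $g,g'$ be standard Gaussian vectors in $\R^m$, not necessarily independent. Let $E\subset\R^m$ and $f:E\to\C$ be Borel, with $|f(x)-f(x')|\le L|x-x'|+L$ on $E$. Then, with absolute constants,
\[
\PP\big(g,g'\in E,\ |f(g)-f(g')|>RL\big)\le Ce^{-cR^2},\qquad R>0.
\]
\end{lemma}
\begin{proof}
We may take $f$ real. The McShane extension $\tilde f(x)=\inf_{y\in E}(f(y)+L|x-y|)$ is $L$-Lipschitz and satisfies $|\tilde f-f|\le L$ on $E$. Apply the Gaussian concentration inequality $\PP(|\tilde f(g)-\mathbb E\tilde f(g)|>RL)\le2e^{-R^2/2}$, see \cite{Ledoux}, to $g$ and to $g'$.
\end{proof}

\section{Randomized estimates}\label{s3}
\subsection{The resampled data}
On an enlarged probability space, let $\phi^0=\phi^\omega$ and let $\phi^1,\phi^2,\dots$ be independent copies of it. Denote by $\phi^j_K$ the part of $\phi^j$ in the shell $K$. For $\vt_K=(h_K,\theta_K)\in\T^d\times[-1,1]^{n_K}$ put
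\[
\phi_K(\vt_K)=\kappa\sum_{j=0}^{n_K}v_j(\theta_K)\,\phi_K^j(\cdot+h_K),\qquad v(\theta)=\frac{(1,\theta)}{\sqrt{1+|\theta|^2}}.
\]
For fixed $\vt_K$ this has the law of $\kappa\phi^0_K$. Such rotations are familiar from the argument of Maurey and Pisier \cite{Pisier}. Write $\vt=(\vt_K)_K$ and $\phi_{\le M}(\vt)=\sum_{K\le M}\phi_K(\vt_K)$. Let $u_\delta(\vt)$ be the solution of \eqref{reg} with initial value $\phi_{\le\Lambda}(\vt)$, and let $\pt_{K,j}$ be the derivative in the $j$th coordinate of $\theta_K$.

The parameters carry a product probability measure. Each $h_K$ is uniform, and each coordinate of $\theta_K$ has a fixed density in $C_c^\infty(-1,1)$. We denote by $E_M$ integration in $(\vt_K)_{K>M}$. It is performed with the Gaussians held fixed.

At each point, $e^{it\Delta}\phi_K^j$ is Gaussian with variance $O(K^{-2s})$. By Bernstein's inequality and a union bound, outside an event of probability $Ce^{-c\kappa^{-2}}$ we have
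\begin{equation}\label{gauss}
\kappa\|e^{it\Delta}\phi^j_K\|_{L^\infty(\R\times\T^d)}\le K^{-s+\nu^2}\qquad\text{for all $K$ and }0\le j\le n_K.
\end{equation}
On this event $|e^{it\Delta}\phi_K(\vt_K)|\le2K^{-\sigma}$, and each derivative in $\theta_K$ is $O(K^{-\sigma})$. In particular $\|P_Ku_2(\vt)\|_\infty\le C_1K^{-\sigma}$ with $C_1=C_1(d)$.

\subsection{Regular fibres}\label{s32}
In the rest of this section and in Section \ref{s4}, the dyadic parameters satisfy
\begin{equation}\label{conf}
N\ge N_0,\qquad N^{-(d+2)/\alpha}\le\e\le1,\qquad\e^{-2/s}\le\Lambda\le N^{C_0},\qquad N^{1/2}\le M\le\Lambda.
\end{equation}
We only consider $\delta\ge\e$, and test functionals with weights $|\xi_j|\le2/\e$.

Fix $\mathbf c$, and let $\psi$ have spectrum in $|n|_\infty\le M$. The \emph{fibre over $\psi$} is the family of solutions $u_\delta$ with initial values $\psi+\sum_{M<K\le\Lambda}\phi_K(\vt_K)$. Let $K^+$ be the largest dyadic number not exceeding $KN^\eta$. The fibre is \emph{regular on $I$} if the following conditions hold for all $\delta$.
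\begin{itemize}
\item[(R1)] For all $K$ and all members of the fibre, $\|P_Ku_2\|_\infty\le C_1K^{-\sigma}$ and, if $\delta\le1$,
\begin{equation}\label{boot}
\|P_Kw_\delta\|_\infty\le\delta^\beta\min\{\delta,K^{-\sigma}\}.
\end{equation}
\item[(R2)] If $M\le K\le\Lambda$ and the parameters of two members $u_\delta,u_\delta'$ agree in the shells up to $K$, then $\|P_{\le K}(u_\delta-u'_\delta)\|_\infty\le N^\nu K^{-s}$.
\item[(R3)] Let $MN^\eta\le K\le\Lambda$, and let $\ell$ have at most $\log N$ points. Let $\Sigma$ be the supremum of $\ell(P_{\le K^+}S_\delta k)$ over all $k$ with spectrum in the shell $K$ and $\|k\|_{L^2}\le K^{-d/2}$. Then
\[
\max_j|\pt_{K,j}\,\ell(P_{\le K^+}u_\delta)|\ge N^{-\nu}K^{-s}\Sigma-1
\]
outside a set of parameters of measure at most $e^{-n_K/2}$.
\end{itemize}
These are closed conditions on $\psi$, and they persist when $t_0$ decreases. Condition (R1) implies
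\begin{equation}\label{hold}
\|P_Ku_\delta\|_\infty\le C_2K^{-\sigma},\qquad\|w_\delta\|_\infty\les\delta^{1+\beta}\log(2/\delta)\les\delta^{1+\beta/2},
\end{equation}
where $C_2=C_1+\sum_{\delta\le1}\delta^\beta$. We take $C_*=C_2\sum_KK^{-s/2}$, so that $|u_\delta|\le C_*$.

\begin{lemma}\label{event}
Outside an event of probability $C\exp(-cT^{-\gamma})$, the bound \eqref{gauss} holds, and the fibre over $\phi_{\le M}(\vt)$ satisfies {\rm(R2)} and {\rm(R3)} on $[0,T]$ for all $\vt,\mathbf c$ and all parameters in \eqref{conf}.
\end{lemma}
\begin{proof}
Under \eqref{gauss}, differentiation of \eqref{reg} and Bernstein's inequality show that the quantities in (R2) and (R3) are $N^C$-Lipschitz in $t,x,\vt,\mathbf c$ and in the points and weights of $\ell$. We may thus restrict these variables to nets of mesh $N^{-\log N}$, at the cost of a negligible error. A net for $m$ real variables has at most $\exp(Cm\log^2N)$ elements.

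For (R2), condition on the shells up to $K$. By \eqref{basic} and Bernstein's inequality, $P_{\le K}u_\delta(t,x)$ is an $O(K^{-s})$-Lipschitz function of the normalized higher Fourier coefficients of the initial value. For each fixed $\vt$ these form a standard Gaussian vector. Lemma \ref{conc} bounds the failure probability at a net point by $C\exp(-cN^{2\nu})$. Since $m\le N^{O(\nu^2)}$, we can sum over the net.

For (R3), fix all the parameters. The vectors $\pt_jv(\theta_K)$ are orthogonal to $v(\theta_K)$, and their Gram matrix is at least $(1+n_K)^{-2}$ times the identity. So the fields $\pt_{K,j}\phi_K$ are jointly independent of $\phi_{\le\Lambda}(\vt)$, and hence of $S_\delta$. Conditionally on $\phi_{\le\Lambda}(\vt)$, the numbers
\[
\pt_{K,j}\,\ell(P_{\le K^+}u_\delta)=\ell(P_{\le K^+}S_\delta\,\pt_{K,j}\phi_K),\qquad1\le j\le n_K,
\]
form a Gaussian vector with covariance at least $c(\kappa K^{-s}\Sigma/n_K)^2$ times the identity. The probability that they all have modulus less than $N^{-\nu}K^{-s}\Sigma$ is therefore at most
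\[
(Cn_K\kappa^{-1}N^{-\nu})^{n_K}\le e^{-n_K}.
\]
Now integrate in the parameters of the shells above $M$. By Markov's inequality, the bad set has measure at most $e^{-n_K/2}$, except with probability $e^{-n_K/2}$. A net is needed only for $\ell$, $\mathbf c$ and the shells up to $M$, so $m\les n_M+\log N$. Since $n_K\ge\frac12N^{\eta\nu^2}n_M$, we can again sum over the net. The term $-1$ in (R3) absorbs the approximation error.

For each $N$ there are $O(\log^CN)$ choices of the other dyadic parameters. The total failure probability for that $N$ is at most $\exp(-N^c)$, and we sum over $N\ge N_0$.
\end{proof}

\section{Nonlinear estimates}\label{s4}
Sections \ref{s41}--\ref{s44} are deterministic, and we assume \eqref{gauss} in them. Sections \ref{s42} and \ref{s44} use \eqref{gauss} only for the shells above $M$.

\subsection{Smooth dependence on parameters}\label{s41}
\begin{lemma}\label{moser}
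Let $\zeta$ range over a cube $Q\subset\R^m$ of side between $1$ and $2$, with $m\le d+1$. Let $U(\zeta)$ solve \eqref{reg} with $H(\zeta,\cdot)$ in place of $G_\delta$. Assume that
\[
|\pt_\zeta^iD^jH|\les\delta^{1-j}\quad(i+j\ge1),\qquad\|\pt^j_\zeta U|_{t=0}\|_{L^2}\les1\quad(j\ge1),
\]
and that $\|U(\zeta)-U(\zeta')\|_\infty\le\delta$ on $Q$. Then $\|\pt^j_\zeta U\|_\infty\les\Lambda^{d/2}$ for all $j\ge1$.

Let moreover $\mathcal L$ be a linear functional on $C(I\times\T^d)$ of norm at most $N^C$. If the oscillation of $\mathcal LU$ on $Q$ is at most $b$, where $b\ge N^{-C}$, then $|\pt_\zeta^j\mathcal LU|\les N^\nu b$ for all $j\ge1$.
\end{lemma}
\begin{proof}
Fix $\zeta_0\in Q$ and let $W=(U-U(\zeta_0))/\delta$, so that $|W|\le1$. At each $(t,x)$, the nonlinearity in the equation for $W$ is
\[
\widetilde H(\zeta,W)=\delta^{-1}\big[H(\zeta,U(\zeta_0)+\delta W)-H(\zeta_0,U(\zeta_0))\big].
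\]
This function and all its derivatives are bounded for $|W|\le1$. Moser's inequality \cite[Chapter 13, \S3]{Taylor} gives $\|\widetilde H(\cdot,W)\|_{H^j(Q)}\les1+\|W\|_{H^j(Q)}$. Gronwall's inequality in $L^2_xH^j_\zeta$ yields $\|W(t)\|_{L^2_xH^j_\zeta}\les1/\delta$ for every $j$. The first claim follows from Sobolev's inequality in $\zeta$ and Bernstein's inequality in $x$. For the second, interpolate between the oscillation bound and the bound $N^C\Lambda^{d/2}$ for a derivative of sufficiently high order.
\end{proof}

We record three bounds on a regular fibre. If the parameters of $u_\delta,u_\delta'$ agree up to the shell $K\ge M$, then (R2) and \eqref{hold} give
\begin{equation}\label{osc}
\|u_\delta-u'_\delta\|_\infty\le N^{O(\nu)}K^{-s}.
\end{equation}
Next, \eqref{pair}, \eqref{boot}, \eqref{hold} and the equation give
\begin{equation}\label{lblock}
|\ell(P_Ku_\delta)|\le N^{O(\nu)}K^{-s}\|\ell\|_K,\qquad|\ell(P_Kw_\delta)|\le N^{O(\nu)}\delta^\beta\min\{\delta,K^{-s}\}\|\ell\|_K.
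\end{equation}
Only $O(\log N)$ of these blocks are nonzero. Finally, any two solutions obeying \eqref{hold} and \eqref{osc} satisfy
\begin{equation}\label{losc}
|\ell(u_\delta-u'_\delta)|\le N^{O(\nu)}\sup_{K'\ge K}K'^{-s}\|\ell\|_{K'}.
\end{equation}
Here we use \eqref{pair} for $P_{\le K}(u_\delta-u_\delta')$ and \eqref{lblock} for the remaining blocks.

\subsection{An oscillatory integral estimate}\label{s42}
Let $\delta_*$ be the power of two in $[N^\eta M^{-s},2N^\eta M^{-s})$. Then $\delta_*\le N^{-s/3}$. For $\delta\le\delta_*$, let $K_\delta$ be the least dyadic number with $K_\delta^s\ge N^{3\eta}/\delta$. Note that $K_\delta\ge MN^\eta$.

A function $A$ of the parameters is a \emph{$\delta$-amplitude} if $|\pt_{K,j}^iA|\les_iN^C$ for all $i\ge0$, all $K\ge K_\delta$ and all $j$, with $C$ independent of $i$. It is then a $\delta'$-amplitude for every $\delta'\le\delta$. By \eqref{osc} and Lemma \ref{moser}, the values of $u_\delta$ and $u_{2\delta}$ are $\delta$-amplitudes on a regular fibre.

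We call $\ell$ \emph{$\delta$-large} if $\|\ell\|_K\ge N^\eta K^s$ for some $K\ge K_\delta$. Otherwise
\begin{equation}\label{small}
\|\ell\|_K\le2N^{4\eta}\max\{K^s,1/\delta\}\qquad\text{for all }K.
\end{equation}

\begin{lemma}\label{phase}
Consider a regular fibre, and let $\delta\le\delta_*$. If $A$ is a $\delta$-amplitude and $\ell$ is $\delta$-large with boundedly many points, then $E_M[Ae^{i\ell(u_\delta)}]$ is negligible.
\end{lemma}
\begin{proof}
\emph{Choice of a shell.} Let $K_0$ maximize $K^{-s+\eta^2}\|\ell\|_K$ over $K\ge K_\delta$. The maximum is at least $N^\eta$, and $\|\ell\|_K\les1/\e$. Hence $K_0\les N^{-\eta}\Lambda$ by \eqref{conf}. Take $K\sim K_0$ and $k$ from Lemma \ref{lnd}, and put $\Gamma=K^{-s}\|\ell\|_{K_0}$. Then $K_\delta\le K\le\Lambda$ and
\begin{equation}\label{Gam}
\Gamma\ge N^{\eta/2},\qquad K'^{-s}\|\ell\|_{K'}\les(K/K')^{\eta^2}\Gamma\quad(K'\ge K).
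\end{equation}

\emph{A lower bound for $\Sigma$.} Write $P_{\le K^+}S_\delta k=e^{it\Delta}k+r_1+r_2$, where
\[
r_1=P_{\le K}(S_\delta k-e^{it\Delta}k),\qquad r_2=P_{\le K^+}(1-P_{\le K})S_\delta k.
\]
The $L^2$ estimate and Bernstein's inequality give $\|r_1\|_\infty\les T^{1/2}$. By \eqref{Gb} and \eqref{hold}, $V_\delta$ is bounded in $L^\infty_tC^{\alpha\sigma}_x$. So the commutator $[P_{\le K},V_\delta]$ has norm $O(K^{-\alpha\sigma})$ on $L^2$. Since $(1-P_{\le K})k=0$, Gronwall's inequality gives $\|(1-P_{\le K})S_\delta k\|_{L^\infty_tL^2_x}\les K^{-\alpha\sigma-d/2}$. Thus $\|r_2\|_\infty\le N^{O(\eta)}K^{-\alpha\sigma}$.

Also $\|(i\pt_t+\Delta)r_j\|_\infty\le N^{O(\eta)}$ for $j=1,2$, and $\|\ell\|_{K^+}\les N^\eta\|\ell\|_{K_0}$. As $K\ge N^{1/2}$, \eqref{pair} shows that $\ell(r_1+r_2)=o(\|\ell\|_{K_0})$ when $T\to0$. Therefore $K^{-s}\Sigma\gtrsim\Gamma$ throughout the fibre.

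\emph{Derivatives of the phase.} Put $\Phi=\ell(u_\delta)$ and $\pt_j=\pt_{K,j}$. By \eqref{osc}, Lemma \ref{moser} applies to any one or two coordinates of $\theta_K$. With \eqref{losc} and \eqref{Gam} it gives
\begin{equation}\label{upper}
|\pt_j^i\pt_{j'}\Phi|\les_iN^{O(\nu)}\Gamma,\qquad i\ge0.
\end{equation}
By \eqref{lblock} and \eqref{Gam}, $|\ell((1-P_{\le K^+})u_\delta)|\le N^{O(\nu)-\eta^3}\Gamma$. Lemma \ref{moser} gives a bound of the same form for its first derivatives. Since $\nu=\eta^4$, (R3) now shows that
\[
\max_j|\pt_j\Phi|\ge\Gamma_0:=N^{-3\nu}\Gamma
\]
outside a set of negligible measure.

\emph{Integration by parts.} Take $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]$. With $\chi_j=\chi(\pt_j\Phi/\Gamma_0)$ we have
\[
1=\prod_j\chi_j+\sum_j(1-\chi_j)\prod_{j'<j}\chi_{j'}.
\]
The first term is supported in a set of negligible measure. In the $j$th term of the sum, integrate by parts $m$ times in the $j$th coordinate. By \eqref{upper} and $n_K\le N^\nu$, the result is $\les_mN^C(N^{O(\nu)}/\Gamma)^m$. Since $\Gamma\ge N^{\eta/2}$ and $m$ is arbitrary, the lemma follows.
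\end{proof}

We shall apply this lemma along a chain of scales. For $\delta\le\delta_*$ let $\delta^+$ be the largest power of two not exceeding $\delta^{1-\beta/10}$. Starting from any $\delta\ge\e$, the map $\delta\mapsto\delta^+$ passes $\delta_*$ after a number of steps bounded in terms of $d,a,s$. With $\varpi=N^{-s\beta/20}$ we have
\begin{equation}\label{step}
N^{O(\eta)}\delta'^{1+\beta/2}\le N^{O(\eta)}\delta^{1+\beta/3}\le\varpi\delta\qquad\text{for }\delta\le\delta'\le\delta^+.
\end{equation}

\subsection{Frequency localization of the average}
The following lemma makes precise that the high modes smooth the nonlinearity. For ODEs, smoothing by averaging along a rough path was developed by Catellier and Gubinelli \cite{CG}.

\begin{lemma}\label{loc}
Assume that the fibre over $\phi_{\le M}(\vt)$ is regular on $I$ for all $\vt$ and $\mathbf c$. Assume also that either $M\le N^{1-\sqrt\eta}$, or $M\le N^{1-\nu^2}$ and $\e\ge\delta_*$. Then $\|P_NE_Mw_\e\|_\infty$ is negligible.
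\end{lemma}
\begin{proof}
\emph{Step 1: translations.} Let $\vt^h$ be obtained from $\vt$ by adding $h$ to $h_K$ for every $K\le M$. The equation commutes with translations, and the $h_K$ with $K>M$ are uniformly distributed. If $p_N$ is the kernel of $P_N$, it follows that
\[
P_NE_Mw_\e(y)=\cP[w_\e(y)],\qquad\text{where}\quad\cP B(\vt)=\int_{\T^d}p_N(h)\,(E_MB)(\vt^h)\,dh.
\]
If $|\pt_h^jB(\vt^h)|\les_jN^{C+(1-c)j}$ for all $j$ and some fixed $c>0$, then $\cP B$ is negligible.

The solution $u_\delta(\vt^h)$ is the translate by $h$ of a member of the fibre over $\phi_{\le M}(\vt)$. By \eqref{hold} and \eqref{osc},
\begin{equation}\label{hosc}
\|u_\delta(\vt^h)-u_\delta(\vt)\|_\infty\le N^{O(\nu)}M^{-s}\qquad\text{for }|h|\les1/M.
\end{equation}
Thus Lemma \ref{moser} applies with $\zeta=Mh$ whenever $\delta\ge\delta_*$. This proves the lemma if $\e\ge\delta_*$. From now on $\e<\delta_*$ and $M\le N^{1-\sqrt\eta}$.

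Call $A$ \emph{slow} if it is a $\delta_*$-amplitude and $|\pt_h^jA(\vt^h)|\les_jN^CM^j$ for all $j$. Products of slow functions are slow. By \eqref{osc}, \eqref{hosc} and the second part of Lemma \ref{moser}, all derivatives of positive order of $u_{\delta_*}$ in $Mh$, or in a coordinate of $\theta_K$ with $K>M$, are $O(\delta_*)$. By \eqref{Gb}, the corresponding derivatives of $V_{\delta_*}$ are bounded. Differentiating the linearized equation, we find that those of its propagator are bounded on $L^2$. Since $\cK_{\delta_*}$ involves only frequencies $O(\Lambda)$, Bernstein's inequality shows that the entries of its integral kernel are slow. So are the entries of $V_{\delta_*}(y)$.

We shall prove the following claim for $\e\le\delta\le\delta_*$:
\begin{equation}\label{claim}
\cP\big[Ae^{i\ell(u_\delta)}\big]\text{ is negligible if $A$ is slow and $\ell$ has boundedly many points.}
\end{equation}
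The bound is uniform once the number of points and the constants in the bounds for $A$ are fixed. The claim implies the lemma. Indeed, by Duhamel's formula and Fourier inversion of $G_\e$ and $G_{2\e}$, the value $w_\e(y)$ is an integral of functions $e^{i\xi\cdot u_\e(y')}$ and $e^{i\xi\cdot u_{2\e}(y')}$. The measure is independent of $\vt$ and has mass at most $N^C$.

If $\ell$ is $\delta$-large, \eqref{claim} follows from Lemma \ref{phase}. We may therefore assume \eqref{small}. Let first $\delta=\delta_*$. By \eqref{losc} and \eqref{hosc}, $\ell(u_\delta(\vt^h))$ oscillates by at most $N^{O(\eta)}$ on cubes of side $1/M$. Lemma \ref{moser} then bounds the $j$th derivatives in $h$ of $Ae^{i\ell(u_\delta)}$ by $C_jN^C(N^{O(\eta)}M)^j$. This proves \eqref{claim} for $\delta=\delta_*$. Since the chain of scales has bounded length, it remains to deduce \eqref{claim} for $\delta$ from \eqref{claim} for $\delta'=\min\{\delta^+,\delta_*\}$.

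\emph{Step 2: Taylor expansion.} Let $\dot G=G_\delta-G_{\delta'}$. For $0\le\tau\le1$, let $U(\tau)$ be the solution with nonlinearity $H=G_{\delta'}+\tau\dot G$. It is the solution $u_\delta$ for another choice of $\mathbf c$, so \eqref{hold} gives $\|U(\tau)-u_{\delta'}\|_\infty\les\delta'^{1+\beta/2}$. By \eqref{step}, Lemma \ref{moser} and the bounds on $F_\delta$,
\[
\|\pt_\tau^jU\|_\infty\les\varpi\delta\quad(j\ge1),\qquad|D^m\dot G|\les\varpi\delta^{1-m}\quad(m\ge0).
\]
The function $\pt_\tau^jU$ solves the equation linearized at $U$, with zero initial value. Its forcing is a sum of terms
\begin{equation}\label{faa}
\begin{aligned}
&D^mH(U)[\pt_\tau^{j_1}U,\dots,\pt_\tau^{j_m}U],&&m\ge2,\quad j_1+\dots+j_m=j,\\
&D^m\dot G(U)[\pt_\tau^{j_1}U,\dots,\pt_\tau^{j_m}U],&&m\ge0,\quad j_1+\dots+j_m=j-1,
\end{aligned}
\end{equation}
with all $j_i\ge1$. We prove by induction that
\begin{equation}\label{logj}
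\|\pt_\tau^jU\|_{L^\infty_tL^2_x}\les_j\delta\,\varpi^{\log_2j}.
\end{equation}
The case $j=1$ is known. For $j\ge2$, put the factor of highest order in $L^2$ and the others in $L^\infty$. The first term in \eqref{faa} is then $O(\delta\varpi^{m-1+\log_2(j/m)})$. In the second we have $1\le m\le j-1$, so the highest order is at least $j/(m+1)$, and the bound is $O(\delta\varpi^{m+\log_2(j/(m+1))})$. Both bounds suffice, because $l-1\ge\log_2l$ for integers $l\ge1$.

By \eqref{logj} and Bernstein's inequality, a Taylor polynomial of $U$ at $\tau=0$ of sufficiently high fixed degree approximates $u_\delta=U(1)$ uniformly, up to any prescribed power of $1/N$. Furthermore, \eqref{lblock}, \eqref{small} and \eqref{step} give
\[
|\ell(u_\delta-u_{\delta'})|\le N^{O(\eta)}\delta'^{1+\beta}/\delta\le\varpi.
\]
We may therefore expand $e^{i\ell(u_\delta-u_{\delta'})}$ as well. Given $D$, we conclude that $Ae^{i\ell(u_\delta)}$ equals, up to $O(N^{-D})$, the product of $Ae^{i\ell(u_{\delta'})}$ with a fixed polynomial in finitely many of the numbers $\ell(\pt_\tau^jU(0))$, $j\ge1$.

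\emph{Step 3: return to exponentials.} By \eqref{faa}, $\pt_\tau^jU(0)$ is built from the functions $D^mG_{\delta'}(u_{\delta'})$ and $D^m\dot G(u_{\delta'})$ by boundedly many products and applications of $\cK_{\delta'}$. We have
\[
\cK_{\delta'}=\cK_{\delta_*}+\cK_{\delta_*}(V_{\delta'}-V_{\delta_*})\cK_{\delta'},\qquad\|V_{\delta'}-V_{\delta_*}\|_\infty\les\delta_*^\alpha\le N^{-s\alpha/3}.
\]
After $l$ iterations of this identity, the remainder has norm $\les_l\Lambda^{d/2}N^{-ls\alpha/3}$ on $L^\infty$. For a large fixed $l$ it contributes $O(N^{-D})$.

What is left is a finite sum of integrals over boundedly many space-time points. Each integrand is the product of $e^{i\ell(u_{\delta'})}$, a slow function, and entries of $D^mG_{\delta'}(u_{\delta'})$ and $D^m\dot G(u_{\delta'})$ at these points. Apply Fourier inversion to the latter factors. All frequencies satisfy $|\xi|\le2/\e$. Thus, up to $O(N^{-D})$, the function $Ae^{i\ell(u_\delta)}$ is an integral of functions $A'e^{i\ell'(u_{\delta'})}$ against a measure that is independent of $\vt$ and has mass at most $N^{C'}$. The functions $A'$ are uniformly slow, and the functionals $\ell'$ have boundedly many points. Applying \eqref{claim} for $\delta'$ with accuracy $N^{-D-C'}$ completes the induction.
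\end{proof}

\subsection{A Lipschitz estimate for the average}\label{s44}
The bound $\e^\alpha$ below follows directly from Lemma \ref{L2}, but it is too weak when $\e\ll M^{-s}$. The improvement reflects the fact that $u_\e(t,x)$ is rarely close to the singular point of $F$.

\begin{lemma}\label{lip}
Suppose that the fibres over $\psi$ and $\psi'$, for the same $\mathbf c$, are regular on $I$. Then, up to a negligible error,
\[
\|E_M(w_\e-w'_\e)\|_{L^\infty_tL^2_x}\les L_M\|\psi-\psi'\|_{L^2},\qquad L_M=\min\big\{\e^\alpha,\ N^{O(\eta)}\e M^{s(1-\alpha)}\big\}.
\]
\end{lemma}
\begin{proof}
The bound $\e^\alpha$ follows from \eqref{basic} and \eqref{four}. It implies the other bound if $\e\ge\delta_*$, so let $\e<\delta_*$. We omit negligible errors.

We first show that, for $\delta<\delta'\le\delta_*$ and a nonnegative $\delta'$-amplitude $A$,
\begin{equation}\label{hardy}
E_M\big[(\delta+|u_\delta(y)|)^{2\alpha-2}A\big]\le N^{O(\eta)}E_M\big[(\delta'+|u_{\delta'}(y)|)^{2\alpha-2}A\big].
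\end{equation}
Since chains have bounded length, we may assume $\delta'\le\delta^+$. Then $|u_\delta-u_{\delta'}|\le\delta$ by \eqref{step}, and we may replace $u_\delta$ by $u_{\delta'}$ on the left. Choose a Schwartz function $\Psi\ge0$ on $\R^2$, with $\Psi\ge1$ on the unit disc and $\widehat\Psi$ supported in that disc. Then
\[
W(z):=\sum_{j\ge0}(2^j\delta)^{2\alpha-2}\Psi\big(z/(2^j\delta)\big)\sim(\delta+|z|)^{2\alpha-2}.
\]
The function $\widehat W$ is supported in $|\xi|\le1/\delta$ and has $L^1$ norm at most $N^C$. Put $\rho=\delta'N^{-5\eta}$. The functional $f\mapsto\xi\cdot f(y)$ is $\delta'$-large if $|\xi|\ge1/\rho$. By Lemma \ref{phase}, in $E_M[W(u_{\delta'}(y))A]$ we may therefore replace $W$ by its smooth projection to $|\xi|\le2/\rho$. Since $|z|^{2\alpha-2}$ is locally integrable on $\R^2$, this projection is $O((\rho+|z|)^{2\alpha-2})$. This proves \eqref{hardy}.

Now put $d_\delta=w_\delta-w'_\delta$ for $\delta<\delta_*$, and $d_{\delta_*}=u_{\delta_*}-u'_{\delta_*}$. Then $u_{2\delta}-u_{2\delta}'=\sum_{\delta<\delta'\le\delta_*}d_{\delta'}$, and $|d_{\delta'}(y)|^2$ is a $\delta'$-amplitude. Let
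\[
x_\delta=\delta^{-1}\sup_{t\in I}\big(E_M\|d_\delta(t)\|_{L^2}^2\big)^{1/2}.
\]
Minkowski's inequality, \eqref{four} and \eqref{hardy} give
\[
x_\delta\le N^{O(\eta)}\sum_{\delta<\delta'\le\delta_*}\delta'^\alpha x_{\delta'}\qquad(\e\le\delta<\delta_*).
\]
Because $N^{O(\eta)}\delta_*^\alpha\ll1$, it follows that
\[
x_\e\le N^{O(\eta)}\delta_*^\alpha x_{\delta_*}\le N^{O(\eta)}\delta_*^{\alpha-1}\|\psi-\psi'\|_{L^2}.
\]
As $\delta_*\ge M^{-s}$, this is the required bound.
\end{proof}

\subsection{Conclusion}
\begin{lemma}\label{mart}
Outside an event of probability $C\exp(-cT^{-\gamma})$, the following holds for all parameters in \eqref{conf} and all $I$. If the fibre over $\phi_{\le M}(\vt)$ is regular on $I$ for all $\vt$ and $\mathbf c$, then
\[
\|P_N(E_M-E_{M/2})w_\e\|_\infty\le N^{O(\nu^2)}(N/M)^{d/2}M^{-s}L_M.
\]
\end{lemma}
\begin{proof}
It suffices to bound the oscillation of $P_NE_Mw_\e(t,x)$ in $\vt_M$. Fix $t,x,\mathbf c$ and two parameters $\vt,\vt'$ that differ only in the shell $M$. Condition on all the Gaussians in the other shells, which we may assume to satisfy \eqref{gauss}.

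Regard $\psi$ as a function of its normalized Fourier coefficients in the shell $M$. Let $E$ be the set of coefficients for which the fibre over $\psi$ is regular on $[0,t]$. By Lemma \ref{lip} and Bernstein's inequality, $P_NE_Mw_\e(t,x)$ satisfies the hypothesis of Lemma \ref{conc} on $E$, with $L=CN^{d/2}M^{-d/2-s}L_M$. Apply that lemma with $R=N^{C_3\nu^2}$. If $C_3=C_3(d,a,s)$ is large, we can sum the failure probabilities over the nets and the dyadic parameters as in Lemma \ref{event}.

Under the hypothesis of the lemma, both coefficient vectors lie in $E$ at every net point with $t\le t_0$. Approximating $t$ from below, we obtain the bound on all of $I$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s5}
\subsection{Existence for \texorpdfstring{$s<1$}{s<1}}\label{s51}
We work on the events of Lemmas \ref{event} and \ref{mart}.

\begin{lemma}\label{closing}
The solutions $u_\delta(\vt)$ satisfy \eqref{boot} on $[0,T]$ for all $\Lambda,K,\vt,\mathbf c$ and all $\Lambda^{-s/2}\le\delta\le1$.
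\end{lemma}
\begin{proof}
Restrict $\Lambda$ by an arbitrary upper bound. There are then finitely many nontrivial inequalities. Their left sides vanish for $t_0=0$, and they are continuous in $t_0$, uniformly in $\vt,\mathbf c$. So it suffices to assume all of them on $I=[0,t_0]$ and to prove
\begin{equation}\label{goal}
\|P_Nw_\e\|_\infty=o(1)\,\e^\beta\min\{\e,N^{-\sigma}\}\qquad\text{as }T\to0,
\end{equation}
uniformly in all parameters. We may assume $N\le4\Lambda$.

If $N^{d+2}\le T^{-1/2}\e^{-\alpha}$, then \eqref{basic} gives
\[
\|P_Nw_\e\|_\infty\les T^{1/2}N^{d/2}\e^{1+\alpha}\le T^{1/4}\e^{1+\alpha/2}N^{-1},
\]
which suffices. Otherwise $N\ge N_0$ and $\e\ge N^{-(d+2)/\alpha}$.

Suppose that $\Lambda>\Lambda':=N^{C_0}$. The functions $G_\delta(u_\delta)$ are bounded in $L^\infty_tC^\sigma_x$. Hence replacing $\Lambda$ by $\Lambda'$ changes $u_\e$ and $u_{2\e}$ by $O(\Lambda'^{-\sigma})$ in $L^\infty_tL^2_x$. By the choice of $C_0$, it changes $P_Nw_\e$ by $O(\e^2N^{-2})$ in $L^\infty$. We may thus assume $\Lambda\le N^{C_0}$. Now \eqref{conf} holds for $N^{1/2}\le M\le\Lambda$, and all the fibres over $\phi_{\le M}(\vt)$ are regular on $I$.

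Let $M$ be the largest dyadic number not exceeding $N^{1-\nu^2}$ if $\e\ge N^{-s/2}$, and not exceeding $N^{1-\sqrt\eta}$ otherwise. In the first case $\e\ge\delta_*$. In both cases $P_NE_Mw_\e$ is negligible by Lemma \ref{loc}. Write
\[
w_\e-E_Mw_\e=\sum_{M<M'\le\Lambda}(E_{M'}-E_{M'/2})w_\e
\]
and apply Lemma \ref{mart}. In the first case we get $\|P_Nw_\e\|_\infty\le N^{O(\nu^2)-s}\e^\alpha$. This gives \eqref{goal}, since $\sigma=s-\nu$ and $N^{-\sigma}\le\e$. In the second case we get
\[
\|P_Nw_\e\|_\infty\le N^{O(\sqrt\eta)}\min\{\e^\alpha N^{-s},\e N^{-s\alpha}\}\le N^{O(\sqrt\eta)-s\alpha/2}\min\{\e,N^{-s}\}.
\]
This gives \eqref{goal}, since $\e^\beta\ge N^{-s\alpha/4}$.
\end{proof}

Take $\vt=0$ and all $c_\delta=1$, and let $\delta\to0$ with $\Lambda\ge\delta^{-2/s}$. By Gronwall's inequality, $u_\delta$ converges in $C([0,T];L^2)$ to the solution $\tilde u$ of the globally Lipschitz problem
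\[
(i\pt_t+\Delta)\tilde u=\mu\widetilde F(\tilde u),\qquad\tilde u(0)=\kappa\phi^\omega.
\]
By Lemma \ref{closing}, $\|P_K\tilde u\|_\infty\le C_2K^{-\sigma}$ for all $K$, with the required probability. This event depends only on $\phi^\omega$, and we take it as $\Omega_T$. On it $|\tilde u|\le C_*$, so $u=\tilde u/\kappa$ solves \eqref{nls}. Since $s'<\sigma$, we have $u\in C([0,T];C^{s'}\cap H^{s'})$.

\subsection{A deterministic difference estimate}
From now on we assume (B), and the small constants are chosen anew. Put
\[
q=\frac{2(d+2)}d,\qquad r=(1+a)q',\qquad\cI f(t)=\int_0^te^{i(t-t')\Delta}f(t')\,dt'.
\]
Then $\frac{1+a}r=\frac1q+\frac ap$, and $q<r<p$ because $a>4/d$. We write $\|\cdot\|_q$ for the norm of $L^q(I\times\T^d)$.

We use the decomposition into frequency cubes of \cite{B93,HTT}, and we estimate differences at the $L^2$ level as in \cite{KK,Luo}. Fix $0<\beta<1$ and $0<2\iota<\beta\min\{a,1\}$. For dyadic $R$, partition $\Z^d$ into cubes $Q$ of side $R$, with sharp projections $\Pi_Q$. Define
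\[
\|w\|_{q,R}=\|\Pi_Qw\|_{L^q_t\ell^2_QL^q_x},\qquad\|w\|_X=\|w\|_{L^\infty_tL^2_x}+\sup_RR^{-\iota}\|w\|_{q,R}.
\]
The sharp projections $\Pi_{\le R}$ to $|n|_\infty\le R$ are uniformly bounded on $X$. By the definition of $X$ and interpolation with Bernstein's inequality,
\begin{equation}\label{emb}
\|P_{\le R}w\|_q\les R^\iota\|w\|_X,\qquad\|P_{\le R}w\|_p\les R^{s_{\mathrm c}+\iota}\|w\|_X.
\end{equation}

\begin{lemma}\label{diff}
We have $\|e^{it\Delta}f\|_X\les\|f\|_{L^2}$ and $\|\cI\Pi_{\le R}f\|_X\les R^\iota\|f\|_{q'}$. If $\|u\|_{\cB^\beta},\|v\|_{\cB^\beta}\le b$, then $\cI F(u)\in X$ and
\[
\|\cI(F(u)-F(v))\|_X\les b^a\|u-v\|_X.
\]
\end{lemma}
\begin{proof}
The Strichartz estimate of Bourgain and Demeter \cite{BD} and Galilean invariance give
\[
\|e^{it\Delta}\Pi_Qf\|_{L^q([0,1]\times\T^d)}\les R^\iota\|\Pi_Qf\|_{L^2}.
\]
Minkowski's inequality yields the first bound. By duality and the Christ--Kiselev lemma \cite{CK}, which applies since $q'<q$, we get $\|\cI f\|_X\les R^\iota\|f\|_{q',R}$ for every $R$. This contains the second bound. Since $\|P_RF(u)\|_{p/(1+a)}\les b^{1+a}R^{-\beta}$ and $p/(1+a)>q'$, it also gives $\cI F(u)\in X$.

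Write $F(u)-F(v)=V(u-v)$ with $V=\int_0^1DF(v+\tau(u-v))\,d\tau$. Estimating spatial differences by H\"older's inequality, we get $\|P_RV\|_{p/a}\les b^aR^{-\beta\min\{a,1\}}$. Multiplication by $P_RV$ couples each cube of side $R$ to boundedly many others. Hence
\[
\|(P_RV)w\|_{q',R}\les\|P_RV\|_{p/a}\|w\|_{q,R}\les b^aR^{\iota-\beta\min\{a,1\}}\|w\|_X.
\]
Apply $\cI$ and sum over $R$.
\end{proof}

\subsection{Existence for \texorpdfstring{$s\ge1$}{s>=1}}\label{s53}
Choose $\sigma<1$ with $(1+a)\sigma>\max\{s_{\mathrm c},s'\}$, and then $0<\beta<\min\{\sigma,(1+a)\sigma-s_{\mathrm c}\}$. Next choose, in this order, a large integer $C_0$ and small numbers $\eta,\iota,b,T$. Exponents $O(\cdot)$ may now depend on $\sigma$ and $C_0$. Put $N_0=T^{-1/(p(d+3))}$. We may assume $\|\phi^\omega\|_{H^\sigma}\le N_0$, since this fails with probability at most $C\exp(-cN_0^2)$.

For $\mathbf h=(h_K)_K$, let $\phi(\mathbf h)$ be obtained from $\phi^\omega$ by translating the shell $K$ by $h_K$. Let $u=u_\Lambda(\mathbf h)$ solve
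\[
(i\pt_t+\Delta)u=\lambda\Pi_{\le\Lambda}F(u),\qquad u(0)=\Pi_{\le\Lambda}\phi(\mathbf h).
\]
It is global by conservation of mass.

\begin{lemma}\label{high}
Outside an event of probability $C\exp(-cT^{-\gamma})$, we have on $[0,T]$, for all $\Lambda,\mathbf h,N$,
\begin{equation}\label{boot2}
\|P_Nu\|_p\le bN^{-\beta},\qquad\|P_Nu\|_r\le bN^{-\sigma}.
\end{equation}
Moreover, $\|P_Nu\|_{L^\infty_tL^2_x}\le N^{-\min\{s,(1+a)\sigma\}+O(\eta)}$ for $N\ge N_0$.
\end{lemma}
\begin{proof}
As in Lemma \ref{closing}, we bound $\Lambda$ arbitrarily, assume \eqref{boot2} on $I$, and improve it by a factor $o(1)$. For $N\le N_0$ both norms are $O(T^{1/p}N^{d/2}N_0)=o(N^{-1})$. So let $N\ge N_0$.

By Lemma \ref{diff}, among solutions with $\cB^\beta$ norm at most $b$, the solution in $X$ is a Lipschitz function of the initial value in $L^2$. Comparing $u$ with its translates, we get $\|(1-\Pi_{\le R})u\|_X\les N_0R^{-\sigma}$. Another application of Lemma \ref{diff} gives
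\begin{equation}\label{cauchy}
\|u_\Lambda-u_{\Lambda'}\|_X\les N_0\Lambda'^{-\sigma}\qquad(\Lambda'\le\Lambda).
\end{equation}
Since $C_0$ is large, we may therefore assume $\Lambda\le N^{C_0}$.

\emph{Concentration.} Let $M\sim N^{1-\eta}$ be dyadic. Condition on the shells up to $M$, and apply Lemma \ref{conc} with $R=N^\eta$ to $P_{\le4N}u(t,x)$. The set $E$ consists of the higher coefficients for which $\|u\|_{\cB^\beta([0,t])}\le b$, and $L=CN^{d/2}M^{-d/2-s}$. The nets now involve $O(\log N)$ variables. As in Lemma \ref{mart}, outside an event of the stated probability, which does not depend on $t_0$, we obtain
\[
\|P_{\le4N}(u(\mathbf h)-u(\mathbf h'))\|_\infty\le N^{-s+O(\eta)}\qquad\text{if }h_K=h'_K\text{ for }K\le M.
\]
Fix $\mathbf h$, and let $U(h)$ be the solution obtained by adding $h$ to $h_K$ for all $K\le M$. By translation invariance of the equation,
\begin{equation}\label{trans}
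\|P_{\le4N}(U(h)-u(\cdot+h))\|_\infty\le N^{-s+O(\eta)}.
\end{equation}
Together with \eqref{boot2}, this gives
\begin{equation}\label{mod}
\|U(h)-U(h')\|_r\les N^{-\sigma}+|h-h'|^\sigma\les M^{-\sigma}(1+M|h-h'|).
\end{equation}

\emph{Frequencies in $h$.} Let $P^h_{\le K}$ and $P_K^h$ be the projections in the variable $h$, and let $p_{\le K}$ be the kernel of the former. For $K\ge M$ put
\[
U_K=P^h_{\le K}U,\qquad e(K)=\sup_h\|U(h)-U_K(h)\|_X.
\]
Let $m$ be the largest integer smaller than $1+a$, and let $\mathcal T_z$ be the Taylor polynomial of $F$ at $z$ of degree $m$. Then $|F(z')-\mathcal T_z(z')|\les|z-z'|^{1+a}$. The function
\[
Y(h)=\int_{\T^d}p_{\le K}(h-h')\,\mathcal T_{U(h')}(U_K(h))\,dh'
\]
has $h$-frequencies at most $BK$, where $B\ge2(m+1)$ is a fixed dyadic number. By \eqref{mod},
\[
\|F(U_K(h))-Y(h)\|_{q'}\les\int_{\T^d}|p_{\le K}(h-h')|\,\|U_K(h)-U(h')\|_r^{1+a}\,dh'\les M^{-(1+a)\sigma}.
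\]
The operator $1-P^h_{\le BK}$ annihilates $Y$ and the free part of $U$. Also $\|U_K(h)\|_{\cB^\beta}\les b$. So Duhamel's formula and Lemma \ref{diff} give
\[
e(BK)\le Cb^ae(K)+C\Lambda^\iota M^{-(1+a)\sigma}.
\]
We start from $e(M)\les N$ and iterate about $\eta\log N/\log B$ times. If $b$ is small enough, we reach some $K\le N/4$ with $e(K)\le N^{-(1+a)\sigma+O(\eta)}$. Since $P_N^hU_K=0$, the function $Z=P_{\le4N}(P^h_NU)(0)$ satisfies
\[
\|Z\|_X\le N^{-(1+a)\sigma+O(\eta)}.
\]

\emph{Closing the bounds.} Applying $P_N^h$ in \eqref{trans} at $h=0$ gives $\|P_Nu-Z\|_\infty\le N^{-s+O(\eta)}=o(N^{-\sigma})$. By \eqref{emb},
\[
\|Z\|_p\le N^{s_{\mathrm c}-(1+a)\sigma+O(\eta)}=o(N^{-\beta}),
\]
and hence
\[
\|Z\|_r\le\|Z\|_q^{\frac1{1+a}}\|Z\|_p^{\frac a{1+a}}\le N^{-\sigma-\frac{a\beta}{1+a}+O(\eta)}=o(N^{-\sigma}).
\]
This improves \eqref{boot2}. The same decomposition of $P_Nu$ gives the $L^\infty_tL^2_x$ bound.
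\end{proof}

Take $\mathbf h=0$. By \eqref{cauchy} and Lemma \ref{high}, $u_\Lambda$ converges in $C([0,T];H^{s'})$ and in $L^p_{t,x}$. Since $p>1+a$, the limit solves \eqref{nls}. Its $\cB^\beta$ norm is at most $b$.

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{main}]
Sections \ref{s51} and \ref{s53} give existence, regularity and the probability bound. When (A) and (B) both hold, the H\"older continuous solution belongs to $\cB$.

Bounded solutions are unique by Gronwall's inequality in $L^2$. The same argument proves (iii) for $s<1$, because $T\|u\|_\infty^a\le T(C_*/\kappa)^a\les1$. For $s\ge1$, (iii) follows from Lemma \ref{diff}.

Finally, assume (B), and let $u,v\in C(I_T;L^2)\cap\cB^{2\beta}(I_T)$ be solutions with the same initial value, for some small $\beta>0$. By Lemma \ref{diff} both belong to $X$. Their $\cB^\beta$ norms on a subinterval tend to zero with its length, uniformly in its position. Thus Lemma \ref{diff} gives $\|u-v\|_X\le\frac12\|u-v\|_X$ on every sufficiently short interval at whose initial point they agree. After finitely many steps we obtain $u=v$ on $I_T$.
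\end{proof}

\end{document}
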